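\documentclass[twoside]{article}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathbb R}
\newcommand{\CR}{\mathcal S^{1,cr}_D}
\newcommand{\Sc}{\mathcal S^{1}_D}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\ds}{\,\mathrm ds}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
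\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\refine}{refine}

\begin{document}
\title{Instance optimality of an adaptive method\\ driven by the primal-dual gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze the adaptive method for the $p$--Dirichlet problem that applies D\"orfler marking to the primal-dual gap between the averaged Crouzeix--Raviart solution and its Marini flux. The method converges linearly and is instance optimal for all $p\in(1,\infty)$, all dimensions $d\ge2$, all right-hand sides in $L^{p'}$ and all bulk parameters $\theta\in(0,1)$. It needs neither coarsening nor a modified marking rule. If the conforming minimizer replaces the averaged solution, local equivalence to the residual estimator fails. That variant still converges and, for small $\theta$, is instance optimal up to a logarithm.
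\end{abstract}

{\small\textit{AMS MSC (2020):} 49M29, 65N12, 65N15, 65N30, 65N50}

\section{Introduction}

\subsection{Available results}

For the $p$--Dirichlet problem, Bartels and Kaltenbach \cite[Theorem 5.2]{BK22} proved that the primal-dual gap between the conforming minimizer and the Marini flux is globally equivalent to the residual estimator of \cite{DK08}, and hence to the error on the same mesh. They left open whether the equivalence is local and whether their adaptive algorithm converges \cite[Remark 5.5]{BK22}. In the introduction of \cite{BK24}, they ask whether adaptive methods driven by the gap converge optimally. The analysis on a fixed mesh has since been advanced by Kaltenbach \cite{Kal} and Storn \cite{Sto}.

For small bulk parameters, optimal rates are known for the conforming, residual-driven approximation of the $p$--Dirichlet problem \cite{BDK12}, and for linear problems with equilibrated flux estimators \cite{KS11,CDGV,BDF}. The restriction on the bulk parameter goes back to \cite{Ste07} and cannot be removed within the axioms of \cite{CFPP}, cf.\ \cite{DK21}. Optimal convergence of an adaptive method for every bulk parameter below one was recently obtained by Diening and Storn \cite{DS26}.

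Instance optimality is stronger than rate optimality: each computed mesh has to compete with all meshes having a fixed fraction of its cardinality. It is known for modified maximum strategies for linear problems in two dimensions \cite{DKS,KrS}, and it can be enforced by coarsening, cf.\ \cite{BDD,FGN}. To our knowledge, it has not been shown for plain D\"orfler marking, even for the Poisson problem and small bulk parameters.

\subsection{Error bounds via convex duality}

Let $\Omega\subseteq\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with Dirichlet boundary $\Gamma_D$, let $p\in(1,\infty)$ and $f\in L^{p'}(\Omega)$. Set $\phi:=\frac1p|\cdot|^p$, $\phi^*:=\frac1{p'}|\cdot|^{p'}$ and $A:=D\phi$. We denote by $u\in W^{1,p}_D(\Omega)$ the minimizer of
\[
I(v):=\int_\Omega\phi(\nabla v)-fv\dx .
\]
Its flux $z:=A(\nabla u)$ satisfies $\Div z=-f$.

For a triangulation $\T$, let $\Sc(\T)$ and $\CR(\T)$ be the conforming and the Crouzeix--Raviart spaces of element-wise affine functions with homogeneous Dirichlet conditions. Let $\Pi_\T$ be the element-wise mean, $f_\T:=\Pi_\T f$, and $\nabla_h$ the element-wise gradient. An element $T$ has the barycenter $x_T$ and the size $h_T:=|T|^{1/d}$. The minimizer of $I$ in $\Sc(\T)$ is $u^c_\T$, and $u^{cr}_\T\in\CR(\T)$ solves
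\begin{equation}\label{eq:cr}
\int_\Omega A(\nabla_hu^{cr}_\T)\cdot\nabla_hw\dx=\int_\Omega f\,\Pi_\T w\dx\qquad\text{for all }w\in\CR(\T).
\end{equation}
By the generalized Marini formula \cite{Mar}, \cite[Proposition 3.1]{Bar21},
\[
z^{rt}_\T|_T:=A(\nabla_hu^{cr}_\T)-d^{-1}f_\T\,(x-x_T)
\]
is a Raviart--Thomas field with divergence $-f_\T$ and zero normal component on $\partial\Omega\setminus\Gamma_D$. For $v\in\Sc(\T)$, the indicators of \cite{BK22}, completed by the data oscillation, are
\begin{align*}
\eta^2_\T(v;T)&:=\int_T\phi(\nabla v)-z^{rt}_\T\cdot\nabla v+\phi^*(z^{rt}_\T)\dx+\osc^2_\T(v;T),\\
\osc^2_\T(v;T)&:=\int_T\big(|\nabla v|^{p-1}+h_T|f-f_\T|\big)^{p'-2}h_T^2|f-f_\T|^2\dx .
\end{align*}
Element quantities are extended to sets of elements by summation, and we abbreviate $\eta^2_\T(v):=\eta^2_\T(v;\T)$, etc. If $f=f_\T$, weak duality gives $I(v)-I(u)\le\eta^2_\T(v)$.

\subsection{Practical realization}

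Let $\tilde u_\T:=\J u^{cr}_\T\in\Sc(\T)$, where $\J$ is the node-averaging operator. This choice, proposed in \cite[Section 6]{BK22}, requires one non-linear solve per step. Meshes are refined by bisection from an initial triangulation $\T_0$, and $\mathbb T$ denotes the set of all conforming meshes obtained in this way.

\begin{algorithm}[AFEM]\label{alg}
Let $\theta\in(0,1)$. For $k=0,1,\dots$:
\begin{description}
\item[('Solve')] Compute $u^{cr}_{\T_k}$ and, from it, $z^{rt}_{\T_k}$ and $v_k:=\tilde u_{\T_k}$.
\item[('Estimate')] Compute $\eta_k^2(T):=\eta^2_{\T_k}(v_k;T)$ for $T\in\T_k$, and their sum $\eta_k^2$.
\item[('Mark')] Select $\M_k\subseteq\T_k$ of minimal cardinality with
\begin{equation}\label{eq:bulk}
\eta_k^2(\M_k)\ge\theta^2\eta_k^2 .
\end{equation}
\item[('Refine')] Set $\T_{k+1}:=\refine(\T_k,\M_k)$.
\end{description}
\end{algorithm}

\subsection{New contributions}

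Our main result, Theorem \ref{thm:main}, is the instance optimality of Algorithm \ref{alg} for all $p$, $d$, $f$ and $\theta$ as above. If $f$ is element-wise constant on $\T_0$, it provides a constant $C$, independent of $f$ and $k$, such that
\begin{equation}\label{eq:intro}
I(v_k)-I(u)\le\eta_k^2\le\min_{\substack{\T\in\mathbb T\\ \#\T\le\#\T_k/C}}\ \min_{v\in\Sc(\T)}I(v)-I(u).
\end{equation}
Thus the gap is bounded by the error on the best mesh of comparable size, whereas \cite[Theorem 5.2]{BK22} bounds it by the error on the current mesh. We also answer both questions of \cite[Remark 5.5]{BK22}, which concern $v_k=u^c_{\T_k}$. Local equivalence is false (Proposition \ref{prop:counter}), although one of the two inequalities holds on patches (Theorem \ref{thm:local}). The algorithm converges nonetheless (Theorem \ref{thm:conf}).

The main new step is Proposition \ref{prop:conc}. It bounds the number of marked elements by the number of points towards which a good mesh is graded, rather than by the cardinality of that mesh. When the bisection tree of an optimal mesh is pruned repeatedly, the numbers of such points add up to at most its cardinality.

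Several tools are adapted from earlier work. Lemma \ref{lem:cons} (ii) is a medius estimate in the sense of \cite{Gud}. The localization of the error in Proposition \ref{prop:loc} is, in essence, due to Veeser \cite{Vee} for $p=2$ and to Storn \cite{Sto} for general $p$; see also \cite{Kal}. We include proofs because we need local versions. The proof of discrete reliability follows the idea of \cite{CGS}, and quasi-orthogonality is used in the relaxed form of \cite{CFPP}. Lemma \ref{lem:neck} combines hole filling \cite{Wid} with a counting argument familiar from compressed net trees \cite{HM}.

\subsection{Outline}

Section \ref{sec:pre} fixes the notation. Section \ref{sec:local} contains the local error estimates, Section \ref{sec:lin} linear convergence, and Section \ref{sec:inst} instance optimality. Section \ref{sec:conf} treats the conforming minimizer. Auxiliary estimates are proved in Appendix \ref{app}.

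\section{Preliminaries}\label{sec:pre}

Unless stated otherwise, $c$ and the constants hidden in $\lesssim$ and $\sim$ depend only on $p$, $\T_0$ and $\Gamma_D$. A constant $c_\eps$ may also depend on $\eps$.

\subsection{Shifted $N$--functions}

For $\xi,\chi\in\R^d$, let $F(\xi):=|\xi|^{(p-2)/2}\xi$ and
\[
Q(\xi,\chi):=|F(\xi)-F(\chi)|^2,\qquad B(\xi,\chi):=\phi(\xi)-\phi(\chi)-A(\chi)\cdot(\xi-\chi).
\]
Let $\varphi_\xi(t):=\int_0^t(|\xi|+s)^{p-2}s\ds$. Its conjugate satisfies $\varphi^*_\xi(t)\sim(|\xi|^{p-1}+t)^{p'-2}t^2$. Both functions are convex and satisfy the $\Delta_2$--condition uniformly in $\xi$. For $s,t\ge0$ and $\eps>0$, we have, cf.\ \cite{DK08} and \cite[Section 2]{Kal},
\begin{gather}
Q(\xi,\chi)\sim(A(\xi)-A(\chi))\cdot(\xi-\chi)\sim\varphi_\xi(|\xi-\chi|)\sim\varphi_\xi^*(|A(\xi)-A(\chi)|),\label{eq:N1}\\
st\le\eps\varphi_\xi(s)+c_\eps\varphi^*_\xi(t),\qquad st\le c_\eps\varphi_\xi(s)+\eps\varphi^*_\xi(t),\label{eq:N2}\\
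\varphi_\xi(t)\le c_\eps\varphi_\chi(t)+\eps Q(\xi,\chi),\qquad\varphi^*_\xi(t)\le c_\eps\varphi^*_\chi(t)+\eps Q(\xi,\chi).\label{eq:N3}
\end{gather}
By \eqref{eq:N1}, $B(\xi,\chi)\sim\int_0^1\varphi_\chi(t|\xi-\chi|)\,\frac{\mathrm dt}t\sim Q(\xi,\chi)$. In particular, $I(v)-I(u)\sim\int_\Omega Q(\nabla v,\nabla u)\dx$ for all $v\in W^{1,p}_D(\Omega)$.

\subsection{Triangulations and bisection}

We use the bisection rule of \cite{Ste08} and assume that $\T_0$ satisfies the matching condition required there. The set $\Gamma_D$ is a non-empty union of closed sides of $\T_0$. Let $\mathbb K$ be the forest of all closed simplices generated from $\T_0$; they are uniformly shape regular. We write $\T\le\T'$ if $\T'$ refines $\T$. For $\M\subseteq\T$, the mesh $\refine(\T,\M)$ is the least $\T'\in\mathbb T$, with respect to $\le$, such that $\T\le\T'$ and $\M\cap\T'=\emptyset$. The following facts are proved in \cite{BDD} for $d=2$ and in \cite[Sections 5, 6]{Ste08} in general.
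\begin{description}
\item[(R.1)] If $\T_{j+1}=\refine(\T_j,\M_j)$ for $0\le j<k$, then $\#\T_k-\#\T_0\lesssim\sum_{j<k}\#\M_j$.
\item[(R.2)] Every $K\in\refine(\T,\{T\})\setminus\T$ satisfies $h_T+\dist(K,T)\lesssim h_K$.
\end{description}
Any $\T\in\mathbb T$ is reached from $\T_0$ by at most $\#\T$ refinements of single elements. Hence (R.1) gives $\#\refine(\T,\T)\lesssim\#\T$.

For $\cB\subseteq\T$, let $\omega(\cB)$ be the set of elements of $\T$ that touch an element of $\cB$, and $\omega(T):=\omega(\{T\})$. Since $\Omega$ is Lipschitz, the elements around a vertex are connected through common sides. Their number is bounded and their sizes are comparable. We need two more geometric facts.
\begin{description}
\item[(G.1)] $h_K\lesssim h_{K'}+\dist(K,K')$ for all $K,K'\in\T\in\mathbb T$.
\item[(G.2)] There are $r_0>0$ and $\gamma>1$ such that, for $x\in\overline\Omega$ and $r\le r_0$, the set $\overline\Omega\cap\partial B_r(x)$ lies in one connected component of $\{y\in\overline\Omega: r/\gamma\le|y-x|\le\gamma r\}$.
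\end{description}
For (G.1), assign to each vertex the size of an adjacent element. The nodal interpolant of these values is comparable to $h_T$ on each $T$ and has a bounded gradient, so it is uniformly Lipschitz on $\overline\Omega$. For (G.2), use bi-Lipschitz charts: since $d\ge2$, a closed half-space meets every annulus centered in it in a connected set. We choose $2r_0$ smaller than the diameter of every side of $\T_0$.

\subsection{Crouzeix--Raviart finite elements}

For a side $S$, let $x_S$ be its barycenter and $P_S$ the orthogonal projection onto its tangent space. The side bubble $b_S$ is the product of the barycentric coordinates of the vertices of $S$, scaled to $\int_Sb_S\ds=1$. For $w\in\CR(\T)$, the function $\J w\in\Sc(\T)$ takes, at each vertex outside $\Gamma_D$, the mean of the adjacent values of $w$. The conforming companion
\[
Ew:=\J w+\sum_Sb_S\int_S(w-\J w)\ds\in W^{1,\infty}_D(\Omega)
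\]
has the same side means as $w$. Therefore $\Pi_\T\nabla Ew=\nabla_hw$.

For $\T\le\T'$ and $w\in W^{1,p}_D(\Omega)+\CR(\T')$, let $\Pi^{cr}_\T w\in\CR(\T)$ have the same means as $w$ on the sides of $\T$. Then $\nabla_h\Pi_\T^{cr}w=\Pi_\T\nabla_hw$. We set $L_\T:=\Pi_\T\Pi^{cr}_\T$.

\subsection{Local error quantities}

We abbreviate $a:=\nabla_hu^{cr}_\T$, $a':=\nabla_hu^{cr}_{\T'}$ and $\bar a:=\Pi_\T\nabla u$. A subscript $T$ denotes the value on $T$. For a side $S$ of $T$, let $j_S:=Q(a_T,a_{T'})$ if $S=T\cap T'$ is interior, $j_S:=\varphi_{a_T}(|P_Sa_T|)$ if $S\subseteq\Gamma_D$, and $j_S:=0$ otherwise. The residual indicators of $u^{cr}_\T$ and, up to equivalence, those of \cite{DK08} are
\begin{align*}
\zeta^2_\T(T)&:=\int_T\varphi^*_{a}(h_T|f|)\dx+|T|\sum_{S\subseteq\partial T}j_S,\\
\eta^2_{res}(v;T)&:=\int_T\varphi^*_{\nabla v}(h_T|f|)\dx+|T|\sum_{T'}Q(\nabla v|_T,\nabla v|_{T'}),
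\end{align*}
where $T'$ runs through the elements sharing a side with $T$. Finally, for $K\in\mathbb K$, let
\[
\mu(K):=\int_K\varphi^*_{\nabla u}(h_K|f|)\dx,\qquad e(K):=\min_{\xi\in\R^d}\int_KQ(\nabla u,\xi)\dx+\mu(K).
\]
These two quantities do not depend on a mesh. They are superadditive: $e(\cP)\le e(K)$ for each non-overlapping family $\cP$ of descendants of $K$, and likewise for $\mu$. In particular, $e(\T')\le e(\T)$ if $\T\le\T'$.

\section{Local a posteriori error estimation}\label{sec:local}

We first control jumps by combining the tangential continuity of a gradient with the normal continuity of a flux.

\begin{lemma}\label{lem:side}
Let $v\in W^{1,p}_D(\Omega)$ and $y\in L^{p'}(\Omega;\R^d)$ with $\Div y\in L^{p'}(\Omega)$. For $T\in\mathbb K$ and $\xi\in\R^d$, set
\[
R_T(\xi):=\int_T\varphi_\xi(|\nabla v-\xi|)+\varphi_\xi^*(|y-A(\xi)|)+\varphi^*_\xi(h_T|\Div y|)\dx .
\]
If $T,T'\in\mathbb K$ intersect in a common side, then $|T|Q(\xi,\xi')\lesssim R_T(\xi)+R_{T'}(\xi')$ for all $\xi,\xi'\in\R^d$. If $S\subseteq\Gamma_D$ is a side of $T$, then $|T|\varphi_\xi(|P_S\xi|)\lesssim R_T(\xi)$.
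\end{lemma}

\begin{proof}
Let $S$ be the side in question and $\tau:=-\int_Sv\,P_S\nabla b_S\ds$. For every affine $\ell$ with gradient $\xi$, we have $\tau-P_S\xi=-\int_S(v-\ell)P_S\nabla b_S\ds$. The trace and Poincar\'e inequalities in $L^1$ give
\[
|\tau-P_S\xi|\lesssim\fint_T|\nabla v-\xi|\dx .
\]
If $S\subseteq\Gamma_D$, then $\tau=0$, and Jensen's inequality yields the second claim.

Let now $S=T\cap T'$, and let $n$ be its unit normal pointing out of $T$. The number $s:=\int_Ty\cdot\nabla b_S+b_S\Div y\dx$ is the negative of the same integral over $T'$. Since $\int_T\nabla b_S\dx=n$,
\[
|s-A(\xi)\cdot n|\lesssim\fint_T|y-A(\xi)|+h_T|\Div y|\dx .
\]
Both displayed bounds also hold for $(T',\xi')$, with the same $\tau$, $s$ and $n$. The map $t\mapsto A(\tau+tn)\cdot n$ is onto $\R$, so there is $\chi\in\R^d$ with $P_S\chi=\tau$ and $A(\chi)\cdot n=s$. Splitting the scalar product in \eqref{eq:N1} into tangential and normal parts gives
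\[
Q(\xi,\chi)\lesssim|A(\xi)-A(\chi)|\,|P_S\xi-\tau|+|A(\xi)\cdot n-s|\,|\xi-\chi| .
\]
We apply \eqref{eq:N2}, absorb by means of \eqref{eq:N1}, and use Jensen's inequality. This gives $|T|Q(\xi,\chi)\lesssim R_T(\xi)$. Likewise, $|T'|Q(\xi',\chi)\lesssim R_{T'}(\xi')$, and the first claim follows.
\end{proof}

For $(v,y)=(u,z)$, \eqref{eq:N1} and \eqref{eq:N3} show that
\begin{equation}\label{eq:Ruz}
R_T(\xi)\lesssim\int_TQ(\nabla u,\xi)\dx+\mu(T).
\end{equation}
Jensen's inequality for $\varphi_\xi$ gives $|T|Q(\bar a_T,\xi)\lesssim\int_TQ(\nabla u,\xi)\dx$ for every $\xi$. Hence, for $T,T'$ with a common side,
\begin{equation}\label{eq:mean}
\int_TQ(\nabla u,\bar a_T)\dx+R_T(\bar a_T)\lesssim e(T),\qquad|T|Q(\bar a_T,\bar a_{T'})\lesssim e(T)+e(T').
\end{equation}
Apply this to the children $K',K''$ of $K\in\mathbb K$, and use the $\Delta_2$--condition for $\mu$. We obtain a constant $c_0\ge2$ with
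\begin{equation}\label{eq:parent}
e(K)\le c_0\,\big(e(K')+e(K'')\big).
\end{equation}

\begin{theorem}[Local equivalence]\label{thm:local}
For all $T\in\T\in\mathbb T$ and $v\in\Sc(\T)$, the following statements hold:
\begin{itemize}
\item[(i)] $\eta^2_\T(v;T)\sim\int_TQ(\nabla v,a)+\varphi_a^*(h_T|f|)\dx$.
\item[(ii)] $\zeta_\T^2(T)+\eta^2_{res}(v;T)\lesssim\eta^2_\T(v;\omega(T))$.
\item[(iii)] $\eta^2_\T(\tilde u_\T;T)\lesssim\zeta^2_\T(\omega(T))$.
\item[(iv)] $\zeta^2_\T(T)\lesssim\sum_{K\in\omega(T)}\int_KQ(\nabla u,a)\dx+\mu(\omega(T))$.
\end{itemize}
\end{theorem}

\begin{proof}
\textit{ad (i).} Let $g:=\nabla v|_T$. The integrand of the gap is $B(g,A^{-1}z_\T^{rt})\sim\varphi_g^*(|A(g)-z^{rt}_\T|)$. On $T$, the Marini formula gives
\begin{equation}\label{eq:sup}
\max_T|A(g)-z^{rt}_\T|\lesssim|A(g)-A(a_T)|+h_T|f_\T|\lesssim\fint_T|A(g)-z^{rt}_\T|\dx .
\end{equation}
By Jensen's inequality, the gap on $T$ is thus equivalent to $\int_TQ(g,a)+\varphi^*_g(h_T|f_\T|)\dx$. Adding the oscillation replaces $f_\T$ by $f$, and \eqref{eq:N3} changes the shift to $a$.

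\textit{ad (ii).} Apply Lemma \ref{lem:side} to $(v,z^{rt}_\T)$. By the proof of (i), $R_T(a_T)$, $R_T(g)$ and both volume terms are bounded by $c\,\eta^2_\T(v;T)$. The same holds on the neighbors of $T$.

\textit{ad (iii).} Let $\beta_T:=h_T^{-1}\|u^{cr}_\T-\tilde u_\T\|_{L^\infty(T)}$. Passing through the sides around a common vertex, we get $|T|Q(a_T,a_K)\lesssim\zeta^2_\T(\omega(T))$ for $K\in\omega(T)$. Lemma \ref{lem:av} and \eqref{eq:N3} then give
\begin{equation}\label{eq:beta}
|T|\varphi_{a_T}(\beta_T)\lesssim\zeta^2_\T(\omega(T)).
\end{equation}
Since $|\nabla\tilde u_\T-a|\lesssim\beta_T$ on $T$, the claim follows from (i).

\textit{ad (iv).} Combine Lemma \ref{lem:side}, \eqref{eq:Ruz} and \eqref{eq:N3}.
\end{proof}

\begin{lemma}[Consistency]\label{lem:cons}
Let $\T\le\T'$ and $\eps>0$.
\begin{itemize}
\item[(i)] For $w\in W^{1,p}_D(\Omega)+\CR(\T')$,
\[
\Big|\int_\Omega(A(a')-A(a))\cdot\nabla_hw\dx\Big|\le\eps\int_\Omega\varphi_a(|\nabla_hw|)\dx+c_\eps\sum_{T\in\T\setminus\T'}\int_T\varphi_a^*(h_T|f|)\dx .
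\]
For $w\in W^{1,p}_D(\Omega)$, this also holds with $\nabla u$ in place of $a'$ and $\T$ in place of $\T\setminus\T'$.
\item[(ii)] For $w\in\CR(\T)$ and $\mathcal W:=\{T\in\T:\nabla w|_T\ne0\}$,
\[
\Big|\int_\Omega(A(a)-A(\bar a))\cdot\nabla_hw\dx\Big|\le\eps\int_\Omega\varphi_{\bar a}(|\nabla_hw|)\dx+c_\eps\,e(\omega(\mathcal W)).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\textit{ad (i).} By \eqref{eq:cr}, the integral equals $\int_\Omega f(L_{\T'}w-L_\T w)\dx$, and this integrand vanishes on the elements of $\T\cap\T'$. In the second case it equals $\int_\Omega f(w-L_\T w)\dx$. Apply \eqref{eq:N2} and Lemma \ref{lem:poin} with $\xi=a_T$.

\textit{ad (ii).} The integral equals $\int_\Omega f(\Pi_\T w-Ew)+(z-A(\bar a))\cdot\nabla Ew\dx$. By Lemma \ref{lem:av}, its modulus is at most
\[
c\sum_{K\in\mathcal W}\sum_{T\in\omega(K)}\big|\nabla w|_K\big|\int_Th_T|f|+|z-A(\bar a_T)|\dx .
\]
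Apply \eqref{eq:N2} with the shift $\bar a_T$ and the first bound in \eqref{eq:mean}. Then change the shift in $\varphi_{\bar a_T}(|\nabla w|_K|)$ to $\bar a_K$. By the second bound in \eqref{eq:mean}, this costs $|T|Q(\bar a_T,\bar a_K)\lesssim e(\omega(K))$.
\end{proof}

\begin{proposition}[Discrete reliability]\label{prop:drel}
For $\T\le\T'$,
\[
\rho^2(\T,\T'):=\int_\Omega Q(a,a')\dx\lesssim\zeta^2_\T(\omega(\T\setminus\T')),\qquad\int_\Omega Q(\nabla u,a)\dx\lesssim\zeta^2_\T .
\]
\end{proposition}

\begin{proof}
Define $v\in\CR(\T')$ by $v(x_S):=u^{cr}_\T(x_S)$ if $S$ is a side of both meshes, and $v(x_S):=\tilde u_\T(x_S)$ otherwise. Then $v=u^{cr}_\T$ on the elements of $\T\cap\T'$. Let $K\in\T'$ lie in $T\in\T\setminus\T'$. Either $v=\tilde u_\T$ on $K$, or $K$ contains a whole side of $T$, so that $h_K\sim h_T$. In both cases $|\nabla_hv-a|\lesssim\beta_T$ on $K$. By \eqref{eq:beta},
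\[
Y:=\int_\Omega\varphi_a(|\nabla_hv-a|)\dx\lesssim\zeta_\T^2(\omega(\T\setminus\T')).
\]
For $w:=u^{cr}_{\T'}-v$, we have $\int_\Omega\varphi_a(|\nabla_hw|)\dx\lesssim\rho^2(\T,\T')+Y$ and
\[
\rho^2(\T,\T')\sim\int_\Omega(A(a')-A(a))\cdot\nabla_hw\dx+\int_\Omega(A(a')-A(a))\cdot(\nabla_hv-a)\dx .
\]
Estimate the first integral by Lemma \ref{lem:cons} (i) and the second by \eqref{eq:N2}, and absorb. For the second claim, argue in the same way with $v:=\tilde u_\T$ and $w:=u-v$.
\end{proof}

The best conforming total error on $\T$ is
\[
\sigma(\T):=\inf_{v\in\Sc(\T)}\big(I(v)-I(u)+\osc^2_\T(v)\big).
\]

\begin{proposition}[Localization]\label{prop:loc}
For every $\T\in\mathbb T$, we have $\int_\Omega Q(\nabla u,a)+Q(a,\bar a)\dx\lesssim e(\T)$ and
\[
\eta^2_\T(\tilde u_\T)\sim\eta^2_\T(u^c_\T)\sim\zeta^2_\T\sim e(\T)\sim\sigma(\T)\sim I(\tilde u_\T)-I(u)+\osc^2_\T(\tilde u_\T).
\]
\end{proposition}

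\begin{proof}
Lemma \ref{lem:cons} (ii) with $w=u^{cr}_\T-\Pi^{cr}_\T u$ and \eqref{eq:mean} give the first claim. Theorem \ref{thm:local} (iv) then yields $\zeta_\T^2\lesssim e(\T)$. The converse follows from Proposition \ref{prop:drel} and \eqref{eq:N3}. By Theorem \ref{thm:local} (i) and (ii), every $v\in\Sc(\T)$ therefore satisfies
\[
\eta^2_\T(v)\sim I(v)-I(u)+e(\T).
\]
Moreover, $\eta^2_\T(\tilde u_\T)\lesssim e(\T)$ by Theorem \ref{thm:local} (iii), and $I(u^c_\T)\le I(\tilde u_\T)$. It only remains to show that $e(\T)\lesssim\sigma(\T)$.

Let $v\in\Sc(\T)$. Testing $\Div(z-A(\nabla v))=-f$ on $T$ with the element bubble gives
\[
h_T|f_\T|\lesssim\fint_T|z-A(\nabla v)|+h_T|f-f_\T|\dx\quad\text{on }T.
\]
By Jensen's inequality, \eqref{eq:N1} and \eqref{eq:N3}, we obtain $e(T)\lesssim\int_TQ(\nabla u,\nabla v)\dx+\osc^2_\T(v;T)$.
\end{proof}

\section{Linear convergence}\label{sec:lin}

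\begin{lemma}[Quasi-orthogonality]\label{lem:qo}
For $\U_0\le\dots\le\U_n$ in $\mathbb T$ and $\eps>0$,
\[
\sum_{i<n}\rho^2(\U_i,\U_{i+1})\le(\eps n+c_\eps)\,e(\U_0).
\]
\end{lemma}

\begin{proof}
For $\T\le\T'$, we have
\[
B(a',a)=B(\nabla u,a)-B(\nabla u,a')-(A(a')-A(a))\cdot(\nabla u-a').
\]
We integrate and apply Lemma \ref{lem:cons} (i) to $w=u-u^{cr}_{\T'}$. By Proposition \ref{prop:loc}, $\int_\Omega\varphi_a(|\nabla_hw|)\dx\lesssim e(\T)$. In the volume term, we change the shift to $\nabla u$, using \eqref{eq:N3} with a sufficiently small parameter. Convexity of $\varphi^*_\xi$ gives $(1-2^{-1/d})\mu(\T\setminus\T')\le\mu(\T)-\mu(\T')$. Altogether,
\[
\rho^2(\T,\T')\le c\int_\Omega B(\nabla u,a)-B(\nabla u,a')\dx+\eps\,e(\T)+c_\eps\big(\mu(\T)-\mu(\T')\big).
\]
Along the meshes $\U_i$, the first and last terms telescope. Proposition \ref{prop:loc} bounds their sums by $c_\eps e(\U_0)$.
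\end{proof}

For $K\in\mathbb K$ contained in an element $T=T(K)$ of $\T$, set
\[
\nu_\T(K):=\int_K\varphi_a^*(h_T|f|)\dx+h_T\sum_{S\subseteq\partial T}\mathcal H^{d-1}(K\cap S)\,j_S .
\]
Then $\nu_\T(\cP)\lesssim\zeta_\T^2(T)$ for every non-overlapping family $\cP$ of descendants of $T$.

\begin{lemma}[Reduction]\label{lem:red}
For $\T\le\T'$ and $\cB\subseteq\T'$,
\[
\zeta^2_{\T'}(\cB)\lesssim\sum_{K\in\cB}\frac{h_K}{h_{T(K)}}\nu_\T(K)+\rho^2(\T,\T').
\]
The sum, extended over all elements of $\T$ and all their descendants, is at most $c\,e(\T)$.
\end{lemma}

\begin{proof}
By \eqref{eq:N1} and \eqref{eq:N3}, replacing $a'$ by $a$ in $\zeta^2_{\T'}(\cB)$ costs a constant factor and the term $\rho^2(\T,\T')$. After this replacement, only sides $S'$ of $K$ lying in $\partial T(K)$ contribute, with the weight $|K|\sim h_K\mathcal H^{d-1}(S')$. For the volume term, use $\varphi_a^*(\lambda t)\le\lambda\varphi_a^*(t)$ for $\lambda\le1$. The second claim follows because $h_K/h_{T(K)}=2^{-i/d}$ in the $i$-th generation below $\T$.
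\end{proof}

For a sequence of meshes $\T_j$, we write $e_j:=e(\T_j)$.

\begin{proposition}[Linear convergence]\label{prop:lin}
For every $\theta\in(0,1]$, there is $m_\theta\in\mathbb N$ with the following property. Let $(\T_j)$ be a nested sequence in $\mathbb T$, starting from any mesh, and let $\M_j\subseteq\T_j\setminus\T_{j+1}$ satisfy \eqref{eq:bulk} with $v_j=\tilde u_{\T_j}$. Then $e_{k+m_\theta}\le\frac12e_k$ for all $k$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:local} (iii), $\theta^2e_j\lesssim\zeta^2_{\T_j}(\omega(\M_j))$. A simplex $K$ belongs to $\omega(\M_j)\subseteq\T_j$ for a bounded number of indices $j$. Indeed, only boundedly many simplices of comparable size in $\mathbb K$ touch $K$, and each is marked at most once. Lemma \ref{lem:red} with the coarse mesh $\T_l$ thus gives
\[
\theta^2\sum_{j=l}^{l+m-1}e_j\lesssim e_l+\sum_{j=l}^{l+m-1}\rho^2(\T_l,\T_j)\le e_l+m^2\sum_{j=l}^{l+m-1}\rho^2(\T_j,\T_{j+1}).
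\]
Sum over $l=k,k+m,\dots,k+(n-1)m$. Lemma \ref{lem:qo} and the monotonicity of $e_j$ yield
\[
\theta^2e_{k+nm}\lesssim\Big(\frac1m+\eps m^2+\frac{c_\eps m}n\Big)e_k .
\]
Choose first $m$ large, then $\eps$ small, and then $n$ large.
\end{proof}

\section{Instance optimality}\label{sec:inst}

\subsection{Concentration of the indicators}

For a finite, non-empty set $X\subseteq\overline\Omega$, let
\[
e_X:=\sup\big\{e(\cP):\ \cP\subseteq\mathbb K\text{ non-overlapping},\ K\cap X=\emptyset\text{ for all }K\in\cP\big\}.
\]
This is the error left after unlimited refinement towards $X$. We call $\V\in\mathbb T$ \emph{$\Lambda$--graded} if $\dist(K,X)\le\Lambda h_K$ for all $K\in\V$. The first lemma reduces the analysis to such meshes.

\begin{lemma}\label{lem:graded}
For every $\eps>0$, there is $\Lambda\ge1$ with the following property. For all $\T\in\mathbb T$ and all $X$, there is a $\Lambda$--graded $\V\le\T$ with $e(\V)\le Z:=e(\T)+e_X$ and
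\[
\zeta_\T^2(\T\setminus\cR)\le c\,\zeta^2_\V(\V\setminus\cR)+\eps Z\qquad\text{for all }\cR\subseteq\V .
\]
\end{lemma}

\begin{proof}
Let $\lambda\ge2$ and $\U_{-1}:=\T_0$. For $i\ge0$, we obtain $\U_i$ from $\U_{i-1}$ as follows: as long as the current mesh has an element $T\notin\T$ with $\dist(T,X)\le\lambda^ih_T$, we refine this element. All these meshes are $\le\T$, so the process terminates. By construction and (R.2),
\begin{equation}\label{eq:grade}
\dist(K,X)>\lambda^ih_K\quad(K\in\U_i\setminus\T),\qquad\dist(K,X)\lesssim\lambda^ih_K\quad(K\in\U_i).
\end{equation}
Each element of $\U_i$ belongs to $\T$ or avoids $X$. Hence $e(\U_i)\le Z$. By Lemma \ref{lem:qo}, there are $n$, depending only on $\lambda$, and $0\le i<n$ with $\rho^2(\U_i,\U_{i+1})\le Z/\lambda$. The mesh $\V:=\U_{i+1}$ is $c\lambda^n$--graded.

Let $K\in\V\setminus\T$ lie in $U\in\U_i$. By \eqref{eq:grade},
\[
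\lambda^{i+1}h_K<\dist(K,X)\le\diam U+\dist(U,X)\lesssim\lambda^ih_U,
\]
so $h_K\lesssim h_U/\lambda$. Touching elements have comparable sizes in both meshes, so this bound extends to all $K\in\omega(\V\setminus\T)$. Proposition \ref{prop:drel} and Lemma \ref{lem:red} for $\U_i\le\V$ give
\[
\rho^2(\V,\T)\lesssim\zeta_\V^2(\omega(\V\setminus\T))\lesssim\lambda^{-1}\zeta^2_{\U_i}+\rho^2(\U_i,\V)\lesssim Z/\lambda .
\]
Each element of $\T\setminus\cR$ lies in an element of $\V\setminus\cR$ or of $\V\setminus\T$. Lemma \ref{lem:red} for $\V\le\T$ thus gives $\zeta^2_\T(\T\setminus\cR)\lesssim\zeta^2_\V(\V\setminus\cR)+Z/\lambda$. It remains to take $\lambda$ large.
\end{proof}

A graded mesh may have far more than $\#X$ elements. Most of them then lie in wide annuli free of $X$, where the discrete error decays away from both ends.

\begin{lemma}\label{lem:neck}
For all $\Lambda\ge1$ and $\eps>0$, there is $C>0$ such that every $\Lambda$--graded $\V$ has a subset $\cR$ with
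\[
\#\cR\le C\,\#X,\qquad\zeta^2_\V(\V\setminus\cR)\le\eps\,e(\V)+Ce_X .
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\Lambda$, and $a$, $\bar a$, $\omega$ refer to $\V$. Let $w:=u^{cr}_\V-\Pi^{cr}_\V u$ and
\[
H(K):=|K|Q(a_K,\bar a_K)\sim\int_K\varphi_{\bar a}(|\nabla w|)\dx .
\]
By Proposition \ref{prop:loc}, Theorem \ref{thm:local} (iv) and \eqref{eq:mean},
\begin{equation}\label{eq:H}
H(\V)\lesssim e(\V),\qquad\zeta_\V^2(K)\lesssim(H+e)(\omega(K)).
\end{equation}
Let $M:=(2J+2)m$. The integer $m\ge2$ will depend only on $\Lambda$, and $J\in\mathbb N$ is chosen last. For $x\in X$, fix an element $K_x\in\V$ containing $x$. We call $(x,n)\in X\times\mathbb Z$ \emph{good} if
\begin{equation}\label{eq:good}
2^{n+M}\le r_0,\qquad h_{K_x}\le2^{n-M},\qquad X\cap\{y:2^{n-M}\le|y-x|\le2^{n+M}\}=\emptyset .
\end{equation}
Let $\cA_t=\cA_t(x,n)$ be the set of elements meeting $\{y:2^{n-t}\le|y-x|\le2^{n+t}\}$.

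\textit{Step 1: Geometry of a good pair.} Let $K\in\cA_{M-m}$, and let $y_0\in K$ with $r:=|y_0-x|\in[2^{n-M+m},2^{n+M-m}]$. Gradedness gives $r/2\le\dist(y_0,X)\lesssim h_K$. By (G.1), $h_K\lesssim2^{-m}r+|y-x|$ for all $y\in K$. For large $m$, we conclude that
\begin{equation}\label{eq:size}
|y-x|\sim h_K\qquad\text{for all }y\in K\in\cA_{M-m},
\end{equation}
with constants independent of $m$ and $J$. After enlarging $m$, these elements lie in $\{y:2^{n-M}\le|y-x|<2^{n+M-1}\}$. In particular, they avoid $X$.

\textit{Step 2: Decay for a good pair.} Let $2m\le t\le M-2m$ and $r_\pm:=2^{n\pm t}$. Let $\cL_\pm$ be the set of elements meeting the component that (G.2) provides for $r=r_\pm$. Each set $\omega(\cL_\pm)$ is connected through sides. By \eqref{eq:size}, for large $m$, it consists of boundedly many elements of size $\sim r_\pm$, the two sets are disjoint, and
\[
\omega(\cL_\pm)\subseteq\cA_{t+m}\setminus\cA_{t-m},\qquad\omega(\cA_t)\subseteq\cA_{t+m}.
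\]
This fixes $m$. Choose a side $S_\pm$ of an element of $\cL_\pm$, taking a Dirichlet side if there is one, and set $w_\pm:=w(x_{S_\pm})$. Define the Crouzeix--Raviart function $\hat w$ by
\[
\hat w(x_S):=\begin{cases}w_--w_+&\text{if }|x_S-x|<r_-,\\ w(x_S)-w_+&\text{if }r_-\le|x_S-x|\le r_+,\\0&\text{if }|x_S-x|>r_+.\end{cases}
\]
Suppose that $S\subseteq\Gamma_D$ and $|x_S-x|\le r_+$. The side of $\T_0$ containing $S$ has diameter greater than $2r_0$, so it meets all spheres about $x$ with radii in $[|x_S-x|,r_+]$. Hence $w_+=0$, and also $w_-=0$ if $|x_S-x|<r_-$. This shows that $\hat w\in\CR(\V)$.

Let $\mathcal I\supseteq\cA_{t-m}$ be the set of elements strictly between the spheres $\partial B_{r_\pm}(x)$. On $\mathcal I$, we have $\nabla_h\hat w=\nabla_hw$. On all other elements that meet neither sphere, $\nabla_h\hat w=0$. If $K$ meets $\partial B_{r_\pm}(x)$, we join its sides to $S_\pm$ within $\omega(\cL_\pm)$ and find
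\[
\big|\nabla\hat w|_K\big|\lesssim r_\pm^{-1}\max_{S\subseteq\partial K}|w(x_S)-w_\pm|\lesssim\max_{K'\in\omega(\cL_\pm)}\big|\nabla w|_{K'}\big| .
\]
By \eqref{eq:N3} and \eqref{eq:mean}, this implies $\int_K\varphi_{\bar a}(|\nabla\hat w|)\dx\lesssim(H+e)(\omega(\cL_\pm))$.

Now insert $\hat w$ into Lemma \ref{lem:cons} (ii). The part of the integral over $\mathcal I$ is equivalent to $H(\mathcal I)$. On the elements meeting the spheres, we use \eqref{eq:N2} and the preceding bound. After absorbing, we get
\[
H(\cA_{t-m})\le H(\mathcal I)\le c\,\big(H(\cA_{t+m})-H(\cA_{t-m})\big)+c\,e(\cA_{t+m}).
\]
Thus $H(\cA_{t-m})\le qH(\cA_{t+m})+e(\cA_{t+m})$, where $q:=c/(1+c)<1$ does not depend on $J$. Taking $t=2m,4m,\dots,2Jm$ gives
\begin{equation}\label{eq:decay}
H(\cA_m)\le q^JH(\cA_{M-m})+J\,e(\cA_{M-m}).
\end{equation}

\textit{Step 3: Counting.} Let $X_n:=X$ for all sufficiently negative $n$. Recursively, let $X_n$ be a maximal subset of $X_{n-1}$ with mutual distances at least $2^n$. Every point of $X$ has distance less than $2^{n+1}$ from $X_n$.

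If $K\in\V$ avoids $X$, then $\dist(x_K,X)\sim h_K$. Choose $n$ with $2^n\le\dist(x_K,X)<2^{n+1}$, and $x\in X_n$ with $|x_K-x|<2^{n+2}$. We call $(x,n)$ the label of $K$. Then $K\in\cA_2(x,n)$, and each pair labels boundedly many elements.

Every label satisfies $2^n\le\diam\Omega$ and, by (G.1), $h_{K_x}\lesssim2^n$. So at most $cM\#X$ labels violate one of the first two conditions in \eqref{eq:good}. Suppose that a label violates the third one because of $y\in X$. Take $y'\in X_{n-M-1}$ with $|y-y'|<2^{n-M}$. Then $0<|x-y'|<2^{n+M+1}$, so one of $x,y'$ lies in $X_{n-M-1}\setminus X_{n+M+1}$. We charge the label to this point. A given point can be charged for at most $2M+2$ values of $n$. For each of them, the separation of $X_n$ leaves at most $c\,2^{Md}$ choices of $x$.

Let $\cR_0$ consist of the elements that meet $X$ or whose label is not good. We have shown that $\#\cR_0\le c_M\#X$.

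\textit{Step 4: Summation.} By \eqref{eq:size}, a given element lies in $\cA_{M-m}(x,n)$, with $(x,n)$ a good label, for at most $cM$ values of $n$. For each $n$, the point $x$ is unique by Step 1, because the points of distinct good labels with the same $n$ are more than $2^{n+M}$ apart. Summing \eqref{eq:decay} over the good labels gives
\[
H(\V\setminus\cR_0)\lesssim Mq^JH(\V)+MJe_X .
\]
Moreover, $e(\V\setminus\cR_0)\le e_X$, and $Mq^J\to0$ as $J\to\infty$. By \eqref{eq:H}, the claim holds for $\cR:=\omega(\cR_0)$ and large $J$.
\end{proof}

\begin{proposition}[Concentration]\label{prop:conc}
For all $\eps>0$, $\T\in\mathbb T$ and finite, non-empty $X\subseteq\overline\Omega$, there is $\cR\subseteq\T$ with $\#\cR\le c_\eps\#X$ and
\[
\zeta^2_\T(\T\setminus\cR)+\eta^2_\T(\tilde u_\T;\T\setminus\cR)\le\eps\,e(\T)+c_\eps e_X .
\]
\end{proposition}

\begin{proof}
Lemmas \ref{lem:graded} and \ref{lem:neck} provide a set $\cR'\subseteq\V$ for which the bound on $\zeta^2_\T(\T\setminus\cR')$ holds. Take $\cR:=\omega(\cR'\cap\T)\subseteq\T$, use Theorem \ref{thm:local} (iii), and rescale $\eps$.
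\end{proof}

\subsection{Comparison with arbitrary meshes}

\begin{theorem}[Instance optimality]\label{thm:main}
Let $d\ge2$, $p\in(1,\infty)$, $f\in L^{p'}(\Omega)$ and $\theta\in(0,1)$. For Algorithm \ref{alg}, the following statements hold, with constants independent of $f$:
\begin{itemize}
\item[(i)] $\eta_k^2\sim I(v_k)-I(u)+\osc^2_{\T_k}(v_k)$ for all $k$.
\item[(ii)] There is $q=q(\theta)\in(0,1)$ with $\eta_{k+j}^2\lesssim q^j\eta_k^2$ for all $j,k\ge0$.
\item[(iii)] For every $\delta>0$, there is $C=C(p,\T_0,\Gamma_D,\theta,\delta)$ such that, for all $k$ and all $\T_*\in\mathbb T$,
\[
\#\T_k\ge C\,\#\T_*\qquad\Longrightarrow\qquad\eta_k^2\le\delta\,\sigma(\T_*).
\]
\end{itemize}
\end{theorem}

\begin{proof}
Statements (i) and (ii) follow from Propositions \ref{prop:loc} and \ref{prop:lin}. We prove (iii).

\textit{Step 1: One marking step.} Recall that $\eta_j^2\sim e_j$ and $\theta<1$. If $\eps$ and then $\kappa\in(0,1)$ are small enough, and if $e_X\le\kappa e_j$, the set $\cR$ of Proposition \ref{prop:conc} satisfies $\eta_j^2(\T_j\setminus\cR)\le(1-\theta^2)\eta_j^2$. By minimality of $\M_j$,
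\begin{equation}\label{eq:mark}
e_X\le\kappa e_j\qquad\Longrightarrow\qquad\#\M_j\le c_\theta\,\#X .
\end{equation}

\textit{Step 2: Pruning.} Let $e_k>0$, and let $\cP_0\in\mathbb T$ satisfy $e(\cP_0)\le\kappa e_k$. Given a partition $\cP_i\subseteq\mathbb K$, let $\cB_i$ be the set of simplices whose two children both belong to $\cP_i$. We obtain $\cP_{i+1}$ by replacing all these pairs by their parents. These partitions need not be conforming. By construction and \eqref{eq:parent},
\[
\sum_{i\ge0}\#\cB_i\le\#\cP_0,\qquad e(\cP_i)\le c_0^i\,e(\cP_0).
\]
Let $X^i$ be the set of barycenters of the simplices in $\cB_i$. Every proper ancestor of an element of $\cP_i$ contains a simplex of $\cB_i$. Thus every simplex avoiding $X^i$ lies in an element of $\cP_i$. If $\cP_i\neq\T_0$, then $X^i\ne\emptyset$ and, by superadditivity, $e_{X^i}\le e(\cP_i)$.

By Proposition \ref{prop:lin}, there is $m=m(\theta)$ with $e_{j+m}\le e_j/c_0$ for all $j$. For $j\le k$, let $i(j):=\lfloor(k-j)/m\rfloor$. Then
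\[
e(\cP_{i(j)})\le c_0^{i(j)}\kappa e_k\le\kappa e_j<e(\T_0).
\]
So $\cP_{i(j)}\ne\T_0$, and \eqref{eq:mark} gives $\#\M_j\le c_\theta\#\cB_{i(j)}$. Each value of $i(j)$ occurs at most $m$ times. By (R.1),
\begin{equation}\label{eq:count}
\#\T_k-\#\T_0\lesssim\sum_{j\le k}\#\M_j\le c_\theta\,m\,\#\cP_0 .
\end{equation}

\textit{Step 3: Conclusion.} Suppose that $\eta_k^2>\delta\sigma(\T_*)$. Then $e_k>0$ and $e(\T_*)\lesssim\delta^{-1}e_k$ by Proposition \ref{prop:loc}. Let $\cP_0$ result from $\T_*$ by $n$ refinement steps in which all elements are marked. By Proposition \ref{prop:lin} with $\theta=1$, we have $e(\cP_0)\le\kappa e_k$ for some $n=n(\kappa,\delta)$. Since $\#\cP_0\le c^n\#\T_*$, \eqref{eq:count} gives $\#\T_k<C\,\#\T_*$ for a suitable $C$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] The choice $\delta=1$ gives \eqref{eq:intro}. It also gives optimal rates: if $\min_{\#\T\le N}\sigma(\T)=\mathcal O(N^{-2s})$, then $\eta_k=\mathcal O((\#\T_k)^{-s})$.
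\item[(ii)] The range of $\theta$ is sharp. For $f=1$, all indicators are positive, so $\theta=1$ marks every element. This is known to be suboptimal for $p=2$ on an $L$--shaped domain.
\item[(iii)] The proof is unchanged if $\#\M_k$ is minimal only up to a fixed factor, if marked elements are bisected a fixed number of times, or if the indicators are replaced by element-wise equivalent ones. By \eqref{eq:sup}, this covers the trapezoidal indicators of \cite{BK22}. The red-green-blue refinement used in the experiments there is not covered.
\end{itemize}
\end{remark}

\section{Marking based on the conforming minimizer}\label{sec:conf}

In this section, $v_k:=u^c_{\T_k}$, and $\eta_k$ refers to this choice. By Proposition \ref{prop:loc}, we still have $\eta_k^2\sim e_k$. However, the bound for $\eta_{res}$ in Theorem \ref{thm:local} (ii) has no converse, even on patches with any prescribed number of layers.

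\begin{proposition}[Failure of local equivalence]\label{prop:counter}
Let $p\in(1,\infty)$, $n\in\mathbb N$, $\Omega=(0,n)\times(0,1)$ and $\Gamma_D=\partial\Omega$. Let $\T=\{T_1,\dots,T_{2n}\}$ arise from cutting the unit squares along parallel diagonals, numbered so that $S_i:=T_i\cap T_{i+1}$ is a side. Let $f$ be the characteristic function of $T_1$. Then $\eta^2_{res}(u^c_\T;T_i)=0$ for all $i\ge2$, but $\eta^2_\T(u^c_\T;T_{2n})>0$.
\end{proposition}

\begin{proof}
There are no interior vertices, so $u^c_\T=0$. This gives the first claim. Suppose that the second one fails. Then $u^{cr}_\T=0$ on $T_{2n}$ by Theorem \ref{thm:local} (i).

Assume that $u^{cr}_\T=0$ on $T_{i+1}$ for some $i\ge2$. Then $u^{cr}_\T$ vanishes at the midpoints of $S_i$ and of the boundary side of $T_i$, so $a_{T_i}$ is orthogonal to $S_{i-1}$. By the normal continuity of $z^{rt}_\T$, it is also parallel to $S_i$. These sides meet at the angle $\pi/4$. Hence $a_{T_i}=0$ and $u^{cr}_\T=0$ on $T_i$. By induction, $u^{cr}_\T$ vanishes at all side midpoints. This contradicts \eqref{eq:cr} for the basis function of $S_1$.
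\end{proof}

The following lemma takes the place of Proposition \ref{prop:lin}.

\begin{lemma}\label{lem:slow}
Let $(\T_j)$ be nested. For $l\le j<l+n$, let $\M_j\subseteq\T_j\setminus\T_{j+1}$ satisfy \eqref{eq:bulk} and $\#\M_j\le N$, where $N\ge1$. If $e_{l+n}>\frac12e_l$, then $n\le c_\theta\log(2N)$.
\end{lemma}

\begin{proof}
For $s\le j$, let $\tilde\rho^2(s,j):=\rho^2(\T_s,\T_j)+\int_\Omega Q(\nabla v_s,\nabla v_j)\dx$. The integral is equivalent to $I(v_s)-I(v_j)$, and $I(v_s)-I(u)\lesssim e_s$. So Lemma \ref{lem:qo} also holds for $\tilde\rho$.

Let $\eps\in(0,1)$. We split $\{l,\dots,l+n-1\}$ into consecutive windows. A window starting at $s$ ends just before the first $j$ with $\tilde\rho^2(s,j)>\eps e_l$. Lemma \ref{lem:qo}, applied with $\eps/2$ to the first meshes of the windows, shows that there are at most $c_\eps$ windows.

For $j$ in the window starting at $s$, Theorem \ref{thm:local} (i) and Lemma \ref{lem:red} give
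\[
\theta^2e_l\lesssim\sum_{K\in\M_j}\Big(\int_Kg\dx+\frac{h_K}{h_{T(K)}}\nu_{\T_s}(K)\Big)+\eps e_l,\qquad g:=Q(\nabla v_s,\nabla_hu^{cr}_{\T_s}).
\]
The function $g$ is constant on the elements of $\T_s$, and $\int_\Omega g\dx\lesssim e_l$. Let $G:=\lceil\log_2(N/\eps)\rceil$. In each step, the integral of $g$ over the marked simplices at least $G$ generations below $\T_s$ is at most $cN2^{-G}e_l\le c\eps e_l$. We absorb the terms $\eps e_l$ by choosing $\eps=\eps(\theta)$ small.

Each simplex is marked at most once. Hence the remaining terms, summed over the window, are at most $c(G+1)e_l$. The window therefore has at most $c\theta^{-2}(G+1)$ indices.
\end{proof}

\begin{theorem}[Convergence and near optimality]\label{thm:conf}
Consider Algorithm \ref{alg} with $v_k=u^c_{\T_k}$.
\begin{itemize}
\item[(i)] For every $\theta\in(0,1)$, we have $\eta_k\to0$ and $I(v_k)\to I(u)$.
\item[(ii)] There is $\theta_*>0$ such that, for $\theta\le\theta_*$ and $\delta>0$, there is $C$ with
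\[
\#\T_k\ge C\,\#\T_*\log(2\#\T_*)\qquad\Longrightarrow\qquad\eta_k^2\le\delta\,\sigma(\T_*)
\]
for all $k$ and $\T_*\in\mathbb T$. Neither $\theta_*$ nor $C$ depends on $f$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:conc}, there is $\kappa\in(0,1)$ such that $e_X\le\kappa e_j$ yields a set $\cR$ with $\#\cR\lesssim\#X$ and $\zeta^2_{\T_j}(\cR)\ge\frac12\zeta^2_{\T_j}$. By Theorem \ref{thm:local} (ii), $\omega(\cR)$ then satisfies \eqref{eq:bulk} with a fixed parameter $\theta_*>0$.

\textit{ad (i).} Suppose that $e_\infty:=\lim e_k>0$. By Proposition \ref{prop:lin}, some mesh $\T$ satisfies $e(\T)\le\kappa e_\infty$. For the set $X$ of its barycenters, $e_X\le\kappa e_\infty$. Hence $\max_T\eta_k^2(T)\ge t\eta_k^2$, with $t>0$ independent of $k$.

Either $\M_k$ is a singleton, or it contains an element with indicator at least $t\eta_k^2/2$. Otherwise two marked elements could be replaced by the maximizing one. So a singleton contained in $\M_k$ satisfies \eqref{eq:bulk} with $\min\{\theta^2,t/2\}$ in place of $\theta^2$. Lemma \ref{lem:slow} with $N=1$ gives $e_k\to0$, a contradiction.

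\textit{ad (ii).} For $\theta\le\theta_*$, the implication \eqref{eq:mark} holds. We repeat Steps 2 and 3 of the proof of Theorem \ref{thm:main}. Taking $X=X^0$ shows that $\#\M_j\lesssim\#\cP_0$ for all $j\le k$. By Lemma \ref{lem:slow}, there is $m\le c_\theta\log(2\#\cP_0)$ such that $e_{j+m}\le e_j/c_0$ whenever $j+m\le k$. With this $m$, \eqref{eq:count} gives the claim.
\end{proof}

We do not know whether the logarithm or the restriction on $\theta$ in Theorem \ref{thm:conf} (ii) is necessary for this variant.

\appendix
\section{Appendix}\label{app}

\subsection{Node averaging and the companion operator}

\begin{lemma}\label{lem:av}
For $w\in\CR(\T)$ and $T\in\T$,
\[
h_T^{-1}\|w-\J w\|_{L^\infty(T)}\lesssim\sum_S\big|P_S[\nabla_hw]_S\big| .
\]
Here $S$ runs through the interior and Dirichlet sides touching $T$, and $[\cdot]_S$ is the jump or the trace, respectively. Moreover, on $T$,
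\[
|\nabla Ew|+h_T^{-1}|Ew-\Pi_\T w|\lesssim\max_{K\in\omega(T)}\big|\nabla w|_K\big| .
\]
\end{lemma}

\begin{proof}
Let $y$ be a vertex of $T$. The values of $w$ at $y$ differ from each other, and from zero if $y\in\Gamma_D$, by sums of jumps $[w]_S(y)=[\nabla_hw]_S\cdot(y-x_S)$. This gives the first bound. The second follows from it, an inverse estimate, and $|b_S|+h_T|\nabla b_S|\lesssim h_T^{1-d}$.
\end{proof}

\subsection{A Poincar\'e inequality for shifted $N$--functions}

\begin{lemma}\label{lem:poin}
Let $T\in\T\le\T'$, $\xi\in\R^d$ and $w\in W^{1,p}_D(\Omega)+\CR(\T')$. Then
\[
\int_T\varphi_\xi\big(h_T^{-1}|L_{\T'}w-L_\T w|\big)\dx\lesssim\int_T\varphi_\xi(|\nabla_hw|)\dx .
\]
For $w\in W^{1,p}(T)$, the same holds with $w$ in place of $L_{\T'}w$.
\end{lemma}

\begin{proof}
On $T$, the constant $L_\T w$ is the average of the side means of $w$. For $w\in W^{1,p}(T)$, the potential estimate on convex sets and the trace inequality give
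\[
|w(x)-L_\T w|\lesssim\int_T|x-y|^{1-d}\,|\nabla w(y)|\,\mathrm dy\quad\text{for a.e.\ }x\in T.
\]
The integral of the kernel in either variable is comparable to $h_T$. Jensen's inequality and Fubini's theorem yield the second claim. Applying it on $T$ and on the elements of $\T'$ in $T$ gives the first claim for $w\in W^{1,p}(T)$.

For general $w$, apply to $\Pi^{cr}_{\T'}w$ the companion operator of the mesh $\T'|_T$, with empty Dirichlet boundary. The result $v\in W^{1,\infty}(T)$ has the same means as $w$ on all sides of $\T'|_T$, so the left-hand side is the same for $v$ and $w$. By Lemma \ref{lem:av} and Jensen's inequality, $\int_T\varphi_\xi(|\nabla v|)\dx\lesssim\int_T\varphi_\xi(|\nabla_hw|)\dx$.
\end{proof}

\end{document}
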